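# On the transonic controversy: a generic profile carries no smooth transonic flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a residual set of $C^\infty$ profiles in the plane, the equations of steady potential gas flow have no $C^5$ solution with a local supersonic region, whatever the circulation and the subsonic Mach number at infinity. No symmetry or convexity is assumed, and the flow need not be close to a given one. This establishes, in the sense of Baire category, the non-existence predicted by Frankl, Guderley and Busemann, of which C. S. Morawetz [*On the non-existence of continuous transonic flows past profiles*, 1956–58] proved a perturbative version. The proof adapts the non-existence argument of G. Métivier and of K. Ndoumajoud and B. Texier for non-hyperbolic Cauchy problems.

## 1. Introduction

We consider steady irrotational flows of a polytropic gas past a *profile*, that is, a $C^\infty$ Jordan curve $\Gamma\subset\mathbb R^2$ with exterior $D$ and normal $\mathbf n$:
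$$\operatorname{div}(\rho U)=0,\quad \operatorname{curl}U=0\quad\text{in } D,\qquad U\cdot\mathbf n=0\quad\text{on }\Gamma. \tag{1.1}$$
The density $\rho$ and the sound speed $c$ are functions of the speed $q=|U|$, given by Bernoulli's law
$$c^2=\rho^{\gamma-1}=1-\tfrac{\gamma-1}{2}q^2,\qquad \gamma>1,\qquad q<q_{\max}:=\sqrt{2/(\gamma-1)}.$$
The Mach number is $M=q/c$. The system is elliptic where $q<q_*:=\sqrt{2/(\gamma+1)}$ (subsonic points), and hyperbolic where $q>q_*$ (supersonic points).

Below a critical speed at infinity, every profile carries a subsonic flow [Sh, Be1]. Smooth flows with a supersonic region can be built by the hodograph method [Be2, BGK], but the profile is then an output of the construction. Frankl [Fr], Guderley [Gu] and Busemann [Bu] argued that a profile given in advance has, in general, no such flow. The question is known as the transonic controversy; see [Be2].

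We prove in Theorem 1 that a generic profile carries no transonic flow of class $C^5$. This follows from Theorem 2, which shows that the mere existence of such a flow constrains the high derivatives of the curvature of $\Gamma$.

Earlier results are of two kinds. Nikolskii and Taganov [NiT] showed that a local supersonic region cannot rest on a straight piece of wall. That obstruction cannot be created by a $C^2$-small change of a strictly convex arc. Morawetz [Mo1, Mo2] started from a given transonic flow past a symmetric profile, and proved that it does not survive perturbations of the wall inside the supersonic region. Cook [Co] treated a lifting profile in the small-disturbance model. These last results ask for much less regularity than ours. On the other hand, they concern the linearized problem, or flows close to the given one, under geometric conditions on that flow. They leave open whether the perturbed profile carries some other transonic flow. To our knowledge, no $C^\infty$ profile was previously known to carry none.

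## 2. Assumptions and results

### 2.1. Generic profiles

We call $U$ a *transonic flow* if it satisfies the following.

**Assumption 2.1.** *The field $U$ is $C^5$ up to $\Gamma$, solves (1.1) with $q<q_{\max}$ in $\overline D$, and*

*(i) $q<q_*$ outside a bounded set;*

*(ii) $q>q_*$ somewhere;*

*(iii) $q\le q_*$ at some point of $\Gamma$.*

Condition (i) is all that we ask at infinity. Condition (iii) only leaves out flows which circle the whole profile at supersonic speed. It holds whenever $\Gamma$ contains a stagnation point, in particular when the circulation is zero.

Let $\mathcal X$ be the set of smooth embeddings $\mathbb R/\mathbb Z\to\mathbb R^2$, with the $C^\infty$ topology. It is open in a Fréchet space, hence a Baire space.

**Theorem 1.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that, for $X\in\mathcal G$, no flow past the image of $X$ satisfies Assumption 2.1.*

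Past such a profile, a $C^5$ flow which is subsonic at infinity and has a stagnation point on the wall is therefore nowhere supersonic. Theorem 1 is proved in Section 3.

### 2.2. A constraint on the curvature

Let $s$ be arclength on $\Gamma$, let $\kappa$ be the curvature, and let $\kappa^{(n)}=\partial_s^n\kappa$. Distances are measured along $\Gamma$.

**Theorem 2.** *Under Assumption 2.1, some point of $\Gamma$ is supersonic. Let $P_0$ be any such point, and let the integer $m$ be the size of $(U,P_0)$, in the sense of Definition 4.3. Then for all $n\ge3$,*
$$\int_\Gamma|\kappa^{(n)}|^2\,ds\le C\Big(1+\int_\Gamma \operatorname{dist}(\cdot,P_0)^2\,|\kappa^{(n)}|^2\,ds\Big), \tag{2.1}$$
*where $C$ depends only on $\gamma$, $m$, $n$ and an upper bound for $\|\kappa\|_{C^{n-1}}$.*

The size records a few low-order bounds on the flow. It is always finite and does not depend on $n$. Theorem 2 is proved in Section 4.

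### 2.3. Remarks

The plan of the proof comes from Métivier [Me] and Ndoumajoud and Texier [NT1]. These authors posit a solution, and estimate a high-frequency piece of the datum by running the equation backward from a later time. A well-chosen datum then violates the estimate. In [NT2], the posited solution is first shown to gain regularity, which removes any relation between its smoothness and that of the datum.

Here the datum is the wall, and the velocity potential plays the role of time. We run the equation toward $P_0$, forward from one end of the supersonic region and backward from the other. The gain of regularity is proved in Appendix A. Baire's theorem, used as in Lewy's example [Le], replaces the lacunary series of [NT1].

The main difficulty lies at the two ends. Waves reflect there infinitely often between the wall and the sonic line, as Guderley and Busemann observed. Since the flow is arbitrary, the sonic line may meet the wall tangentially, to any order, and may oscillate. We use the multiplier method of Friedrichs and Morawetz. When the flow accelerates strictly, the first-order term of the differentiated equation has a favorable sign [Ku]. We have no such sign, and instead choose a multiplier which cancels that term near both ends.

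We prove nothing about flows less regular than $C^5$, nor about any particular profile, such as the circle.

## 3. Non-existence: proof of Theorem 1

We admit Theorem 2. Given $m\ge1$ and $\xi_0\in\mathbb Q/\mathbb Z$, let $\mathcal E_{m,\xi_0}$ be the set of $X\in\mathcal X$ whose image carries a transonic flow $U$ which is supersonic at $P_0=X(\xi_0)$, with $(U,P_0)$ of size $m$.

The supersonic part of $\Gamma$ is open and non-empty. Hence these countably many sets contain every profile that carries a transonic flow, and it suffices to show that each is nowhere dense. Suppose instead that the closure of $\mathcal E_{m,\xi_0}$ contains a $C^n$ neighborhood of some $X_0$ in $\mathcal X$. We may take $n\ge3$.

### 3.1. The profile

Let $0\neq\chi\in C_c^\infty(-1/2,1/2)$, and let $\mathbf n_0$ be a unit normal at $X_0(\xi_0)$. The curves
$$X_0(\xi)+2^{-j(n+1)}\chi\big(2^j(\xi-\xi_0)\big)\,\mathbf n_0$$
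converge to $X_0$ in $C^n$. For $j$ large, we can thus pick $X_j\in\mathcal E_{m,\xi_0}$ within $2^{-j}$ of the $j$th curve in $C^{n+2}$.

The $X_j$ are bounded in $C^{n+1}$, so their curvatures $\kappa_j$ are bounded in $C^{n-1}$. Moreover,
$$\pm\kappa_j^{(n)}=\frac{\det(X_j',X_j^{(n+2)})}{|X_j'|^{n+3}}+O(1)=2^j\,\frac{\det(X_j',\mathbf n_0)}{|X_j'|^{n+3}}\,\chi^{(n+2)}\big(2^j(\xi-\xi_0)\big)+O(1).$$

### 3.2. Conclusion

The leading term above is supported within $O(2^{-j})$ of $\xi_0$, where $\det(X_j',\mathbf n_0)$ is bounded away from zero. So the left-hand side of (2.1) is at least $c2^j$, with $c>0$, while the integral on the right is bounded. The constant in (2.1) is independent of $j$. This is a contradiction for $j$ large, and Theorem 1 follows. ∎

## 4. Supersonic regions: proof of Theorem 2

### 4.1. Potential and stream function

Let $y$ be the stream function, defined by $\nabla y=\rho U^\perp$, with $U^\perp=(-U_2,U_1)$. Since no mass crosses $\Gamma$, it is single-valued, and we normalize it by $y=0$ on $\Gamma$. Let $x$ be a local potential: $\nabla x=U$.

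Where $q>0$, the pair $(x,y)$ is a local chart. Its coordinate fields $\partial_x=U/q^2$ and $\partial_y=U^\perp/(\rho q^2)$ are globally defined. Let $\theta$ be the angle of $U$, and set
$$\sigma=\int_q^{q_*}\frac{\rho}{q}\,dq,\qquad K(\sigma)=\frac{1-M^2}{\rho^2}.$$
Then $K(0)=0$ and $K'=(\gamma+1)M^4/\rho^3>0$. The flow is supersonic where $\sigma<0$. System (1.1) takes Chaplygin's form $\theta_x=-\sigma_y$, $\theta_y=K(\sigma)\sigma_x$, so that
$$\sigma_{yy}+\big(K(\sigma)\sigma_x\big)_x=0. \tag{4.1}$$

### 4.2. The sonic picture

The first lemma is a form of the monotonicity law of [NiT]. We derive it from Lax's Riccati equation [La], so as to assume nothing about the sonic set.

**Lemma 4.1.** *We have $\sigma_y\ge0$ at every supersonic point where $y>0$. Moreover, some point of $\Gamma$ is supersonic.*

*Proof.* In the bounded open set $S=\{q>q_*\}\cap D$, let $\lambda=\sqrt{-K}$ and $\partial_\pm=\partial_y\pm\lambda\partial_x$. Equation (4.1) gives
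$$\partial_\mp\partial_\pm\sigma=\frac{\lambda'(\sigma)}{2\lambda}(\partial_\pm\sigma-\partial_\mp\sigma)\,\partial_\pm\sigma.$$
Hence $R_\pm=\sqrt\lambda\,\partial_\pm\sigma$ satisfies
$$\partial_\mp R_\pm=-\tfrac14K'\lambda^{-5/2}R_\pm^2.$$

Consider a maximal integral curve of $\partial_\mp$ in $S$. It is parametrized by $y$, over a bounded interval, with bounded velocity. So it has two endpoints, and each is sonic or lies on $\Gamma$. Along the curve, either $R_\pm\equiv0$, or $R_\pm$ has a strict sign and $(1/R_\pm)'=\frac14K'\lambda^{-5/2}$.

If an endpoint at level $y_1$ is sonic, then $\lambda^2\le C|y-y_1|$, so $\lambda^{-5/2}$ is not integrable there. Thus a sonic upper endpoint forces $R_\pm\ge0$, and a sonic lower endpoint forces $R_\pm\le0$.

If the curve contains a point with $y>0$, its upper endpoint is not on $\Gamma$. At such a point, $2\sqrt\lambda\,\sigma_y=R_++R_-\ge0$.

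If no point of $\Gamma$ were supersonic, all endpoints would be sonic, so that $R_\pm\equiv0$. Then $q$ would be locally constant in $S$ and equal to $q_*$ on $\partial S$. This contradicts (ii). ∎

The second lemma says that the sonic line is non-degenerate. See [WX] for related results on nozzle flows.

**Lemma 4.2.** *Let $P$ be a sonic point. Suppose that $y(P)>0$, or that $P\in\Gamma$ and $\partial_y$ points into $D$ at $P$. Then $\sigma_y(P)>0$.*

*Proof.* Follow the forward integral curve of $\partial_y$ from $P$. On it $y>0$, except possibly at $P$. By Lemma 4.1, $\sigma$ is nondecreasing wherever it is negative. Hence $\sigma\ge0$ along the curve, and $\sigma_y(P)\ge0$.

Suppose that $\sigma_y(P)=0$. On any compact piece of the curve, (4.1) gives
$$\sigma_{yy}=-K'\sigma_x^2-K\sigma_{xx}\le C\sigma.$$
By Gronwall's lemma, $\sigma\equiv0$. The curve thus stays in the compact set $\{q=q_*\}$ and does not meet $\Gamma$ after $P$, so it is defined for all $y\ge y(P)$. But $y$ is bounded on that set. ∎

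### 4.3. The supersonic bubble

Consider the maximal open arc of $\Gamma$ which contains $P_0$ and on which $q>q_*$. By (iii), it has two sonic ends, which may coincide. Changing $U$ into $-U$ if necessary, we assume that $\partial_y$ points into $D$ along the closed arc.

We parametrize the closed arc by the potential $x\in[x_-,x_+]$, with $P_0$ at $x=x_0$. Flowing it along $\partial_y$ gives an immersion, through which we view $\sigma$ as a function of $(x,y)$.

Since $y$ is bounded on $\{q\ge q_*\}$, the function $\sigma(x,\cdot)$ has a first zero $h(x)$. We have $h>0$ in $(x_-,x_+)$ and $h(x_\pm)=0$. By Lemma 4.2 and the implicit function theorem, $h\in C^5([x_-,x_+])$.

From now on $K$ stands for $K(\sigma(x,y))$. By Lemma 4.2 again,
$$K=\alpha z,\qquad z:=y-h(x),\qquad \alpha\in C^4,\quad\alpha>0, \tag{4.2}$$
on the set $\Omega_m=\{x_-\le x\le x_+,\ 0\le y\le h(x)+1/m\}$, for $m$ large.

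**Definition 4.3.** *The size of $(U,P_0)$ is the least integer $m\ge1$ such that $\sigma$ is defined on $\Omega_m$ and satisfies there (4.2) and*
$$x_+-x_-,\ \ \|h\|_{C^2},\ \ \|\sigma\|_{C^2},\ \ \|\alpha\|_{C^1}\le m,\qquad \alpha,\ \ q,\ \ q_{\max}-q,\ \ h(x_0)\ge 1/m.$$

Below, constants $C$ depend only on $\gamma,m,n$. Let
$$\ell(x)=\frac{(x-x_-)(x_+-x)}{x_+-x_-}.$$
Then $h\le C\ell$ and $\ell(x_0)\ge1/C$. For $0<a\le\ell(x)$ we have $h(x\pm a)\ge0$, so Taylor's formula gives $|h'|\le h/a+Ca$. Taking $a=\min(\ell,\sqrt h)$, we find $h'^2\le Ch/\ell$. Therefore
$$h\le C\ell,\qquad h'^2+h\le C(h/\ell)^{1/2}. \tag{4.3}$$

### 4.4. The differentiated equations

On the wall, orient $s$ along the flow, with $\kappa=-d\theta/ds$. Writing $Q(\sigma)=1/q$, we have
$$\sigma_y=\kappa(s)Q(\sigma),\qquad ds/dx=Q(\sigma)\qquad\text{on } y=0.$$

Fix $n\ge3$ and let $u=\partial_x^n\sigma$. We differentiate (4.1) and the wall condition $n$ times in $x$:
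$$Lu:=u_{yy}+Ku_{xx}+(n+2)K_xu_x=f, \tag{4.4}$$
$$\mathcal Bu:=(u_y-ru)|_{y=0}=Q^{n+1}\kappa^{(n)}+f_0,\qquad r:=\kappa\,Q'(\sigma). \tag{4.5}$$
The remainders have the following form, where $F$ denotes various smooth functions.

- The term $f$ is a sum of products $F(\sigma)\prod\partial_x^{j_i}\sigma$, with $\sum j_i=n+2$ and $1\le j_i\le n$. In each product, $\sum(j_i-2)_+\le n-2$.
- The term $f_0$ is a sum of products $\kappa^{(j_0)}F(\sigma)\prod_{i\ge1}\partial_x^{j_i}\sigma$, with $\sum_{i\ge0} j_i=n$ and all $j_i\le n-1$. In each product, $\sum_{i\ge1}(j_i-2)_+\le n-3$.

For a $C^5$ flow, these computations are justified in Appendix A.

### 4.5. Weights

Set
$$\mu=2n+3,\qquad p=\tfrac32\mu=3n+\tfrac92,\qquad c_*=\frac1{5m},$$
and define $h_0>0$ by $8\mu m^2\sqrt{2h_0}=c_*/2$.

Let $\tilde h=h_0F_0(h/h_0)$, where $F_0$ is smooth, $0\le F_0'\le1$, $F_0(a)=a$ for $a\le1$, and $F_0$ is constant for $a\ge2$. Let $\omega=\tilde h'/\tilde h$. Then $\omega=h'/h$ where $h\le h_0$, and $\omega=0$ where $h\ge2h_0$. By (4.3),
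$$|\omega|\le2|h'|/h,\qquad \omega^2+|\omega'|\le Ch^{-3/2}\ell^{-1/2}. \tag{4.6}$$

Given a large parameter $\Lambda$, we let
$$\tau(x)=\int_{x_0}^x\big(\Lambda\ell^{-1/2}+\ell^{-1}\big),\qquad A=\tilde h^p\sinh\tau,\qquad V=\tilde h^p\,\tau'\cosh\tau .$$
These weights satisfy
$$A'=V+p\omega A,\qquad |A|\le\min(\Lambda^{-1}\ell^{1/2},\ell)\,V,\qquad |V'|\le C\Lambda V/h. \tag{4.7}$$

We write $C_\Lambda$ for constants which may also depend on $\Lambda$ and on the bound for $\|\kappa\|_{C^{n-1}}$. Since $\ell^{-1/2}$ is integrable and $\ell^{-1}=(x-x_-)^{-1}+(x_+-x)^{-1}$,
$$C_\Lambda^{-1}\le V\ell^2h^{-p}\le C_\Lambda,\qquad |A|\le C_\Lambda|x-x_0|\,h^p/\ell. \tag{4.8}$$

Let $\delta=\Lambda^{-3/4}$. We assume $\delta\le1/(2m^2)$, and work in
$$\Omega=\{x_-<x<x_+,\ 0<y<(1+\delta)h(x)\}.$$
Unless a domain is indicated, double integrals are over $\Omega$ and single integrals are over the wall $y=0$. We use the norms
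$$\|w\|_0^2=\iint Vh^{-2}w^2+\int Vh^{-1}w^2,\qquad \|w\|_1^2=\iint V(w_y^2+hw_x^2)+\int Vh\,(w_y^2+hw_x^2).$$

### 4.6. The linear estimate

We call $w$ *admissible* if it is $H^2$ in $\Omega$ over each compact subinterval of $(x_-,x_+)$, vanishes for $z\ge3\delta h/4$, and satisfies $\|w\|_0+\|w\|_1<\infty$.

**Proposition 4.4.** *There is $\Lambda_0=\Lambda_0(\gamma,m,n)$ such that, for $\Lambda\ge\Lambda_0$ and admissible $w$,*
$$\begin{aligned}\iint V(w_y^2+hw_x^2)&+\Lambda^{-2}\int Vh\,(w_y^2+hw_x^2)\\ &\le C\Lambda^{-1/2}\iint\frac{V\ell}{h}|Lw|^2+C_\Lambda\int(x-x_0)^2h^{p-2}|\mathcal Bw|^2+C_\Lambda\|w\|_0^2.\end{aligned} \tag{4.9}$$

*Proof.* **1. The multiplier.** Let $\mathcal Mw=Aw_x+Bw_y+Ew$, with
$$B=\mu A\omega y+V\beta,\qquad E=\tfrac\mu4A\omega,\qquad \beta=\tfrac12(z+\delta h)_++\Lambda^{-2}z.$$
These coefficients are locally Lipschitz, and
$$2\,Lw\,\mathcal Mw=\partial_xP_1+\partial_yP_2+c_{11}w_x^2+c_{12}w_xw_y+c_{22}w_y^2+c_0ww_x. \tag{4.10}$$
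Here the fluxes are
$$P_1=A(Kw_x^2-w_y^2)+2BKw_xw_y+2EKww_x,\qquad P_2=2Aw_xw_y+B(w_y^2-Kw_x^2)+2Eww_y,$$
and the coefficients are
$$\begin{aligned}c_{11}&=-A'K+\mu AK_x+(BK)_y-2EK,& c_{22}&=A'-B_y-2E,\\ c_{12}&=-2B_xK+2(n+1)K_xB,& c_0&=-2E'K+2(n+1)K_xE.\end{aligned}$$
Since $A'=V+p\omega A$ and $p=3\mu/2$, the first two reduce to
$$c_{22}=V(1-\beta_y),\qquad c_{11}=V\big((\beta K)_y-K\big)+\mu AZ,\qquad Z:=K_x+\omega(yK_y-K).$$

**2. The diagonal terms.** Let $k=|z|+\delta h$ and $e=w_y^2+kw_x^2$. By (4.2),
$$(\beta K)_y-K=\begin{cases}\alpha|z|+O(\Lambda^{-2}|z|)&\text{if } z<-\delta h,\\ \tfrac12\alpha\delta h+O\big((\delta+\Lambda^{-2})\delta h\big)&\text{if }|z|<\delta h.\end{cases}$$
For $\Lambda$ large, we thus have $(\beta K)_y-K\ge c_*k$ and $1-\beta_y\ge c_*$.

Where $h\le h_0$, the terms $\alpha h'$ in $Z$ cancel, leaving $Z=z(\alpha_x+\omega y\alpha_y)$. Where $h\ge h_0$, the function $Z$ is bounded. So $|Z|\le Ch$ throughout $\Omega$, and (4.7) gives
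$$\mu|AZ|\le C\Lambda^{-1}Vh\le C\Lambda^{-1/4}Vk.$$

**3. The cross term.** We have
$$\partial_x(\mu A\omega y)=\mu y\big(V\omega+A(p\omega^2+\omega')\big).$$
On the support of $\omega$, $|y\omega|\le4m$ and $|K|\le m\sqrt{2h_0k}$. By the choice of $h_0$, the term $\mu yV\omega$ contributes at most $\frac12c_*V\sqrt k$ to $|c_{12}|$.

Next we use $|K|\le Ch$, $|K_x|\le C(|h'|+h)$, and (4.3), (4.6), (4.7). They show that the other contributions of $\mu A\omega y$ are at most
$$C|A|(h/\ell)^{1/2}\le C\Lambda^{-1}V\sqrt h\le C\Lambda^{-5/8}V\sqrt k.$$

The first term of $\beta$ is bounded by $\delta h$, has bounded derivatives, and is supported where $|K|\le C\delta h$. It contributes at most
$$CV(\Lambda\delta^2h+\delta h)\le C\Lambda^{-1/8}V\sqrt k.$$
The second term of $\beta$ contributes at most $C\Lambda^{-1}V|z|$.

Since $2\sqrt k\,|w_xw_y|\le e$, Steps 2 and 3 give, for $\Lambda$ large,
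$$c_{11}w_x^2+c_{12}w_xw_y+c_{22}w_y^2\ge\tfrac12c_*Ve. \tag{4.11}$$

**4. The other interior terms.** The same bounds, together with $|w_x|\le(e/\delta h)^{1/2}$ and $|\beta|\le2\delta h$, give
$$|c_0|\le CVh^{-1/2},\qquad |\mathcal Mw|\le C\Lambda^{-5/8}V(\ell/h)^{1/2}\big(\sqrt e+|w|/h\big).$$
Hence
$$2|Lw\,\mathcal Mw|+|c_0ww_x|\le\tfrac14c_*Ve+C\Lambda^{-5/4}\frac{V\ell}{h}|Lw|^2+C_\Lambda Vh^{-2}w^2. \tag{4.12}$$

**5. The wall.** At $y=0$, we have $B=-\Lambda^{-2}Vh$, $K=-\alpha h$ and $w_y=\mathcal Bw+rw$. Therefore
$$-P_2=\Lambda^{-2}Vh(w_y^2+\alpha hw_x^2)-2(Aw_x+Ew)\mathcal Bw-(Arw^2)_x+\big((Ar)'-2Er\big)w^2.$$
Here $|E|\le C|A|/h$ and $|(Ar)'|+|Er|\le C_\Lambda V/h$. By (4.8), $A^2/(Vh^2)\le C_\Lambda(x-x_0)^2h^{p-2}$. Young's inequality then yields
$$-P_2+(Arw^2)_x\ge\tfrac12\Lambda^{-2}Vh(w_y^2+\alpha hw_x^2)-C_\Lambda(x-x_0)^2h^{p-2}|\mathcal Bw|^2-C_\Lambda Vh^{-1}w^2. \tag{4.13}$$

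**6. The ends.** We integrate (4.10) over $\Omega\cap\{x'<x<x''\}$. At $x=x'$ and $x=x''$, this leaves terms bounded by $\int|P_1|\,dy+|Ar|\,w^2(x,0)$.

Since $|A|+Vh\le C\ell V$ and $w$ is admissible, these terms are at most $\ell(x)G(x)$, for some $G\in L^1(x_-,x_+)$. As $1/\ell$ is integrable at neither end, they tend to zero along suitable sequences $x'\to x_-$ and $x''\to x_+$.

We insert (4.11)–(4.13), use $e\ge\delta(w_y^2+hw_x^2)$, and divide by $c_*\delta/4$. This gives (4.9). ∎

### 4.7. Bounds for the remainder terms

**Lemma 4.5.** *The function $\sigma$ is smooth in the region $\delta h/2\le z\le h/(2m^2)$, $x_-<x<x_+$, and there*
$$|\partial_x^j\partial_y^i\sigma|\le C_{\Lambda,i,j}\,h^{1-i-3j/2}.$$

*Proof.* Let $(x_1,y_1)$ be a point of the region, and $h_1=h(x_1)$. On a disc of radius $\delta/C$ centered at the origin, the function
$$S(\bar x,\bar y)=h_1^{-1}\sigma\big(x_1+h_1^{3/2}\bar x,\ y_1+h_1\bar y\big)$$
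is bounded in $C^2$. It solves $S_{\bar y\bar y}+(K_1(S)S_{\bar x})_{\bar x}=0$, with $K_1(S)=K(h_1S)/h_1$. By (4.2), $K_1(S)\ge\delta/C$ on the disc, and all derivatives of $K_1$ are bounded uniformly in $h_1$. Interior Schauder estimates bound all derivatives of $S$ at the origin. ∎

Let $\zeta=\zeta_0(z/(\delta h))$, where $\zeta_0$ is smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[3/4,\infty)$. We let $v=\zeta u$.

**Lemma 4.6.** *If $\|v\|_0<\infty$, then for every $\eta>0$,*
$$\iint\frac{V\ell}{h}|Lv|^2+\int h^{p-2}f_0^2\le C_\Lambda\big(1+\|v\|_0^2\big),\qquad \|v\|_0^2\le\eta\|v\|_1^2+C_{\Lambda,\eta}.$$

*Proof.* Introduce
$$t=\int_{x_0}^xh^{-3/2}. \tag{4.14}$$
By (4.3), $t$ ranges over $\mathbb R$, and $\log h$ and $\log\ell$ are Lipschitz in $t$. We cut $(x_-,x_+)$ into intervals $I$ of length $\delta/C$ in the variable $t$.

For $C$ large, $|I|\le1$ and $h$ varies on $I$ by a factor of at most $1+\delta/10$. So every segment $I\times\{y\}$, $y>0$, which meets the support of $\zeta$ lies in $\Omega$. Up to factors $C_\Lambda$, all our weights are constant on $I$, and $|I|$ is equal to $h^{3/2}$.

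We use the scaled Gagliardo–Nirenberg inequalities. For $|\varphi|\le m$, $N\ge1$ and $i_1+\dots+i_l=i\le N$, they read
$$\int_I|\varphi^{(i_1)}\cdots\varphi^{(i_l)}|^2\le C|I|^{2(N-i)}\int_I\big(|\varphi^{(N)}|^2+|I|^{-2N}\big),$$
$$\int_I|\varphi^{(N)}|^2\le\int_I\big(\eta|I|^2|\varphi^{(N+1)}|^2+C_\eta|I|^{-2N}\big).$$
Take $\varphi=\sigma_{xx}(\cdot,y)$ and $N=n-2$. By the description of $f$ and $f_0$ in Section 4.4,
$$\int_If^2\le C_\Lambda\int_I(u^2+h^{6-3n}),\qquad \int_If_0^2\le C_\Lambda\int_Ih^3(u^2+h^{6-3n}),$$
$$\int_Iu^2\le\int_I\big(\eta h^3u_x^2+C_{\Lambda,\eta}h^{6-3n}\big).$$

We multiply these inequalities by the weights and sum over the segments, in $\Omega$ and on the wall. We use
$$V\ell/h\le CVh^{-2},\qquad h^{p+1}\le C_\Lambda V/h,\qquad V\le C_\Lambda h^{p-2}.$$
The last of these shows that the terms $h^{6-3n}$ have bounded contributions.

Finally, $u=v$ outside the strip $\delta h/2\le z\le\delta h$. In that strip, Lemma 4.5 gives
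$$V(h^{-2}u^2+hu_x^2)\le C_\Lambda h^{5/2},\qquad |[L,\zeta]u|\le C_\Lambda h^{-1-3n/2}.$$
By (4.8), $V\ell h^{-1}|[L,\zeta]u|^2\le C_\Lambda h^{1/2}$. Since $Lv=\zeta f+[L,\zeta]u$, the lemma follows. ∎

### 4.8. Endgame

We take $\Lambda=\Lambda_0$. The function $v$ is admissible. This is clear if the flow is $C^\infty$, and is Proposition A.1 in general.

On the wall, $v=u$. So Proposition 4.4, equation (4.5) and the first bound of Lemma 4.6 give
$$\|v\|_1^2\le C_\Lambda\Big(1+\|v\|_0^2+\int(x-x_0)^2|\kappa^{(n)}|^2\,dx\Big).$$
The second bound of Lemma 4.6, with $\eta$ small, absorbs the term $\|v\|_0^2$:
$$\|v\|_0^2+\|v\|_1^2\le C_\Lambda\Big(1+\int(x-x_0)^2|\kappa^{(n)}|^2\,dx\Big).$$

On the interval $I_0=\{|x-x_0|\le1/(2m^2)\}$ we have $h\ge1/(2m)$, so all weights are bounded below. There we read (4.5) as an equation for the curvature:
$$Q^{n+1}\kappa^{(n)}=v_y-rv-f_0.$$
The three terms on the right are controlled in $L^2(I_0)$ by $\|v\|_1$, $\|v\|_0$ and Lemma 4.6, respectively. Hence
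$$\int_{I_0}|\kappa^{(n)}|^2\,dx\le C_\Lambda\Big(1+\int(x-x_0)^2|\kappa^{(n)}|^2\,dx\Big). \tag{4.15}$$

On the arc, $dx=q\,ds$ with $q_*\le q<q_{\max}$. Since $\ell(x_0)\ge1/C$, we have $|x-x_0|\le C\operatorname{dist}(\cdot,P_0)$ on the arc, and $\operatorname{dist}(\cdot,P_0)\ge1/C$ on $\Gamma\setminus I_0$. Thus (4.15) implies (2.1), and Theorem 2 is proved. ∎

## Appendix A. Regularity of the posited flow

**Proposition A.1.** *Under Assumption 2.1, for all $n\ge3$ and $\Lambda\ge\Lambda_0$, the function $\zeta\,\partial_x^n\sigma$ is admissible.*

In this appendix, constants may depend on the flow and the profile. Those written $C$ are still independent of $\Lambda$.

### A.1. The induction

Let $u_n=\partial_x^n\sigma$, in the sense of distributions. The wall traces of $u_n$ and $\partial_yu_n$ are the $x$-derivatives of those of $\sigma$ and $\sigma_y$. Consider the property
$$\|\zeta u_n\|_0+\|\zeta u_n\|_1<\infty,\qquad\text{with } p=3n+\tfrac92. \tag{$\mathrm R_n$}$$
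By (4.8) and Lemma 4.5, it does not depend on $\Lambda$. It holds for $n=3$, since $\sigma\in C^5$.

If it holds for all $n$, then $\partial_xu_n=u_{n+1}$ is locally $H^1$. By (4.4), $u_n$ is then locally $H^2$, and Proposition A.1 follows.

So we assume $(\mathrm R_{n-1})$, and let $v=\zeta u_n$. Since $p$ increases by $3$ at each step, $\|v\|_0<\infty$. Equations (4.4) and (4.5) hold in the sense of distributions. To see this, mollify $\sigma$ in $x$ and pass to the limit in the chain rule, using the Gagliardo–Nirenberg inequalities. Lemma 4.6 now gives
$$\iint\frac{V\ell}{h}|Lv|^2+\int h^{p-2}|\mathcal Bv|^2<\infty. \tag{A.1}$$

The traces $v_0$ and $v_1$ of $v$ and $v_y$ are locally $L^2$. They are the traces that appear in Green's formula:
$$L(1_{y>0}v)=1_{y>0}Lv+v_1\otimes\delta_{y=0}+v_0\otimes\delta'_{y=0}.$$
In particular, they transform in the usual way under the change of coordinates below.

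It remains to prove $\|v\|_1<\infty$. Following Friedrichs, we regularize along a non-characteristic vector field. We choose one which almost commutes with $h^2L$ near the ends.

### A.2. Adapted coordinates

Let $k_0=1/(16m^2)$. Let $\chi_0$ be smooth, with values in $[0,1]$, equal to $1$ on $[-k_0,\infty)$ and to $0$ on $(-\infty,-2k_0]$. For $0\le y\le(1+1/(2m^2))h$, set
$$b=\chi_0(K)\,yh'/h,\qquad T=h^{3/2}(\partial_x+b\,\partial_y),\qquad \nu=\sqrt h\,h'.$$
Then $|b|\le2m$ and $1+Kb^2\ge1/2$.

With $t$ as in (4.14) and $\Upsilon=y/h$, we have $Tt=1$ and $T\Upsilon=\nu(\chi_0(K)-1)\Upsilon$. The latter vanishes on the wall, for $\Upsilon\ge1$, and for $|t|$ large.

We label each integral curve of $T$ by the value $Y$ of $\Upsilon$ at $t=0$. Then $(t,Y)$ are $C^4$ coordinates, independent of $\Lambda$, with
$$\partial_t=T,\qquad \partial_Y=h\Upsilon_Y\partial_y.$$
The function $\Upsilon(t,Y)$ is equal to $Y$ for $Y\ge1$, and is independent of $t$ near $t=\pm\infty$. Its derivative $\Upsilon_Y$ is bounded above and below. Up to factors $C$,
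$$dx\,dy\simeq h^{5/2}\,dt\,dY,\qquad w_t^2+w_Y^2\simeq h^2(w_y^2+hw_x^2). \tag{A.2}$$

**Lemma A.2.** *We have $h^2L=a_0\mathcal P$, where $a_0=\Upsilon_Y^{-2}(1+Kb^2)$ is bounded above and below, and*
$$\mathcal P=\partial_Y^2+\partial_t(a_1\partial_t+a_2\partial_Y)+a_3\partial_t+a_4\partial_Y.$$
*The coefficients $a_1,\dots,a_4$ are $C^2$, are bounded together with their first derivatives, and satisfy*
$$|\partial_ta_i|+|\partial_t^2a_i|\le Cg,\qquad g:=h^{3/2}\ell^{-1/2}.$$

*Proof.* For bounded $t$, this follows from the regularity of the coordinates. For $|t|$ large, we use the coordinates $(t,\Upsilon)$, which differ from $(t,Y)$ by a change independent of $t$. With $\mathcal D=h^{3/2}\partial_x=\partial_t-\nu\Upsilon\partial_\Upsilon$,
$$h^2L=\partial_\Upsilon^2+\alpha(\Upsilon-1)\big(\mathcal D^2-\tfrac32\nu\mathcal D\big)+(n+2)\big(h^{3/2}\alpha_x(\Upsilon-1)-\alpha\nu\big)\mathcal D.$$

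It suffices to check that the $t$-derivatives of orders one to three of $\alpha$, $\alpha_x$, $h^{3/2}$ and $\nu$ are $O(g)$. For the first three functions these derivatives are $O(h^{3/2})$, because $dx/dt=h^{3/2}$. For the last, $\nu_t=\frac12hh'^2+h^2h''$ is $O(g)$ by (4.3), and its next two derivatives are $O(h^{3/2})$. ∎

### A.3. Regularization

Let $J=(1-\varepsilon^2\partial_t^2)^{-1}$, the convolution in $t$ with $(2\varepsilon)^{-1}e^{-|t|/\varepsilon}$. All weights below are products of powers of $V$, $h$ and $\ell$, so their logarithms are Lipschitz in $t$. For $\varepsilon\le\varepsilon(\Lambda)$, the operators
$$J,\qquad \varepsilon\partial_tJ,\qquad \varepsilon^2\partial_t^2J=J-1$$
thus have norm at most $3$ on the corresponding weighted $L^2$ spaces. We also have
$$[a,J]=-\varepsilon^2J\,(2\partial_t\circ a_t-a_{tt})\,J. \tag{A.3}$$

Let $w=Jv$. It vanishes for $Y\ge1+3\delta/4$, and $\|w\|_0\le C\|v\|_0$.

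*1. Interior regularity.* Write $\mathcal Pv=h^2Lv/a_0$ with all derivatives to the left of the coefficients, and apply $J$. This gives
$$w_{YY}=\partial_YF_1+F_2,\qquad F_1=-J\big(\partial_t(a_2v)+a_4v\big).$$
By (A.1), the functions $w,w_t,w_{tt},F_1,\partial_tF_1,F_2$ all belong to $L^2(Vh^{-2}dx\,dy)$. Hence $w_Y$ and $w_{tY}$ belong to $H^{-1}$, together with their gradients, on each rectangle $(j,j+1)\times(0,1+\delta)$.

We now use the Lions–Nečas lemma [Ne]: on a rectangle, a distribution $\varphi$ with $\varphi,\nabla\varphi\in H^{-1}$ belongs to $L^2$, and
$$\|\varphi\|_{L^2}\le C(\|\varphi\|_{H^{-1}}+\|\nabla\varphi\|_{H^{-1}}).$$
Summing over $j$ with the weights, we find $w_Y,w_{tY}\in L^2(Vh^{-2}dx\,dy)$.

*2. The commutator.* We have $\mathcal Pw=J\mathcal Pv+[\mathcal P,J]v$. Let $\varpi=V\ell h^{-5/2}$. By (A.3), Lemma A.2 and (A.2),
$$\iint\varpi\,|[\mathcal P,J]v|^2\,dt\,dY\le C\iint\varpi g^2(w_t^2+w_Y^2)\,dt\,dY\le C\iint V(w_y^2+hw_x^2)\,dx\,dy.$$
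Together with (A.1), this yields
$$\iint\frac{V\ell}{h}|Lw|^2\le C\iint V(w_y^2+hw_x^2)+C_\Lambda, \tag{A.4}$$
with constants independent of $\varepsilon$. The right-hand side is finite by Step 1. In particular, $w_{YY}$ is locally $L^2$, so $w$ is locally $H^2$.

*3. The wall.* Let $\varrho=h\,\Upsilon_Y(t,0)$. The traces of $w$ and $w_Y$ are $Jv_0$ and $J(\varrho v_1)$, where $v_1=rv_0+\mathcal Bv$. By (A.1) and $Vh\le C_\Lambda h^{p-2}$, the wall part of $\|w\|_1$ is finite. So $w$ is admissible.

Moreover,
$$\varrho\,\mathcal Bw=J(\varrho\,\mathcal Bv)-[\varrho r,J]v_0,\qquad |\partial_t(\varrho r)|+|\partial_t^2(\varrho r)|\le Ch^{3/2}.$$
By (A.3) and (A.1), uniformly in $\varepsilon$,
$$\int h^{p-2}|\mathcal Bw|^2\le C\int h^{p-2}|\mathcal Bv|^2+C\int h^{p-1}w^2\le C_\Lambda. \tag{A.5}$$

*4. Conclusion.* We apply Proposition 4.4 to $w$, and insert (A.4) and (A.5). The constant $C$ in (A.4) is independent of $\Lambda$. Thanks to the factor $\Lambda^{-1/2}$ in (4.9), the corresponding term is absorbed once $\Lambda$ is large enough.

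For such a $\Lambda$, the norm $\|w\|_1$ is bounded as $\varepsilon\to0$. Since $w$ and its traces converge locally in $L^2$ to $v$ and its traces, we obtain $\|v\|_1<\infty$. This proves $(\mathrm R_n)$, and Proposition A.1. ∎
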